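\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newcommand{\real}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Area}{Area}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Ricci Flow Emerging from Three-Dimensional Singularities\\ without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Carson showed that Ricci flow recovers from certain rotationally symmetric degenerate neckpinches at the rate at which they form. We study the first singular time of an arbitrary Ricci flow on a closed three-manifold. At a Type-II singularity which part of the manifold survives, there are two alternatives. Either the maximal curvatures a time $t$ before and a time $t$ after the singularity are asymptotic to the same multiple of $t^{-2+2/k}$, with $k$ odd, or neither is $O(t^{-2+\eps})$ for any $\eps>0$. We find the exact rate of recovery, and a Bryant soliton cap, for every neck singularity of finite order. We also show that any complete flow which emerges from the singular metric, with bounded curvature at positive times, is compact and is the singular Ricci flow of Kleiner and Lott.
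\end{abstract}

\tableofcontents

\section{Introduction}

A Ricci flow on a closed three-manifold has a canonical continuation past its singularities, as Perelman predicted \cite{P1,P2}. Kleiner and Lott \cite{KL} constructed this \emph{singular Ricci flow} as a limit of flows with surgery. Bamler and Kleiner \cite{BK} proved that it is unique among flows satisfying the canonical neighborhood assumption. The construction is by compactness, and gives no rate at which the flow leaves a singularity.

Precise information has come from symmetric examples. Angenent, Caputo, and Knopf \cite{ACK} continued the flow through the rotationally symmetric neckpinches of \cite{AK}, and found that the curvature decays like $|\log t|/t$. Carson \cite{C1} treated the degenerate neckpinches of Angenent, Isenberg, and Knopf \cite{AIK}. There the curvature decays like $t^{-2+2/k}$, which is also its rate of blow-up. Other singular initial metrics were treated in \cite{C2}, and general rotationally symmetric flows, without asymptotics, in \cite{BHZ}.

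Without symmetry, there are results on the set of singular times \cite{KL2}, on the singular set \cite{FL}, on the convergence of time slices \cite{Li}, and on flows near cylinders \cite{BL}. Recent uniqueness theorems for singular initial data, such as \cite{FLS}, assume a bound $|\Rm|\le C/t$. This bound fails after a neckpinch.

In this paper we remove the symmetry from \cite{ACK} and \cite{C1} in dimension three, and we do not restrict to specially prepared initial metrics. The rates are listed in Table \ref{tab}. In the Type-II case even the constants before and after the singularity agree.

\begin{table}[h]
\centering
\begin{tabular}{l c c}
\toprule
Asymptotics of $\max R$ & Before the singularity & After the singularity\\
\midrule
$k=2$ & $1/|t|$ & $|\log t|/t$\\
$k\ge4$ even, $c>0$ & $1/|t|$ & $C_*t^{-2+2/k}$\\
$k\ge3$ odd & $C_*|t|^{-2+2/k}$ & $C_*t^{-2+2/k}$\\
$k\ge4$ even, $c<0$ & $C_*|t|^{-2+2/k}$ & extinct\\
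\bottomrule
\end{tabular}
\caption{Curvature near a singularity of order $k$ at time $0$. Here $C_*=k^{-2}|c|^{-2/k}$.}
\label{tab}
\end{table}

\subsection{Main Theorems}

Let $g(t)$, $t\in[-t_0,0)$, be a Ricci flow on a closed, connected, oriented three-manifold $M$, singular at time $0$. We assume that $M$ contains no embedded $\real P^2$. This can be arranged by passing to a double cover. Let $\M$ be the singular Ricci flow which continues $g(t)$, and let $\M_t$ be its time slices. Then $\M_0$ is the open set $\Omega\subset M$ on which the curvature stays bounded.

We call $p\in M$ a \emph{cylindrical point} if $(M,|t|^{-1}g(t),p)$ converges, as $t\nearrow0$, to the round cylinder of scalar curvature $1$. An end of $\Omega$ is \emph{attached} to $p$ if each neighborhood $E$ of the end satisfies $d_t(p,E)\to0$ as $t\nearrow0$. A cylindrical point has \emph{infinite order} if, for every $\gamma>0$, we have $|t|R\to1$ uniformly on $B_t(p,|t|^\gamma)$. Otherwise it has \emph{finite order}.

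For a small fixed $r>0$ put
$$R_-(t)=\sup_{B_t(p,r)}R,\qquad t<0.$$
The singularity at $p$ is \emph{Type-II} if $|t|R_-(t)$ is unbounded for every $r$. Each end of $\Omega$ is a horn. Fix a cross-sectional sphere $\Sigma$ of the horn. For small $t>0$, let $D_t$ be the closure of the component of $\M_t\setminus\Sigma$ on the side of the end, and put
$$R_+(t)=\sup_{D_t}R,\qquad t>0.$$
This is infinite if $D_t$ is not compact.

\begin{theorem}\label{main}
Every end of $\Omega$ is attached to a cylindrical point. Let $p$ be a cylindrical point of finite order. Then there are an integer $k\ge2$ and a number $c\ne0$, with $c=1$ if $k=2$, for which the following holds. Put
$$Q(t)=\frac{\bigl|\log|t|\bigr|}{|t|}\quad(k=2),\qquad Q(t)=k^{-2}|c|^{-2/k}|t|^{-2+2/k}\quad(k\ge3).$$
\begin{itemize}
\item \textbf{At the singular time:} One end is attached to $p$ for each sign with $c(\pm1)^k>0$, and there are no others.
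\item \textbf{Before:} If two ends are attached, then $R_-(t)=[1+o(1)]/|t|$. Otherwise $R_-(t)=[1+o(1)]Q(t)$.
\item \textbf{After:} For each attached end and all small $t>0$, $D_t$ is a compact three-ball and
$$R_+(t)=[1+o(1)]\,Q(t).$$
Rescaled at the points where this maximum is attained, the flow converges as $t\searrow0$ to the Bryant soliton.
\end{itemize}
\end{theorem}

We do not decide whether an end can be attached to a point of infinite order. The next two theorems hold in either case.

\begin{theorem}\label{samerate}
Suppose that an end is attached to a cylindrical point $p$, and that the singularity at $p$ is Type-II. If either $R_-$ or $R_+$ is $O(|t|^{-2+\eps})$ for some $\eps>0$, then $p$ has finite order, $k$ is odd, and
$$\lim_{t\searrow0}\frac{R_+(t)}{R_-(-t)}=1.$$
\end{theorem}

In \cite{ACK} and \cite{C1} an emerging flow is only required to attain its initial data on the regular set. We show that this determines the flow. Nothing is assumed about its topology, or about its curvature as $t\searrow0$.

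\begin{theorem}\label{unique}
Let $U$ be a component of $\Omega$, contained as an open set in a connected oriented three-manifold $M'$. Let $g'(t)$, $0<t<t_*$, be a complete Ricci flow on $M'$ with bounded curvature on compact time intervals. Suppose $g'(t)\to g(0)$ in $C^\infty_{\mathrm{loc}}(U)$ as $t\searrow0$. Then $M'$ is compact, and $g'$ is isometric to the part of $\M$ emerging from $U$, by an isometry extending the identity of $U$.
\end{theorem}

The set $U$ has finitely many ends \cite{KL}. So Theorem \ref{main} shows that such a flow exists whenever these ends are attached to points of finite order.

\subsection{Outline of Techniques}

The formal picture is as follows. A cross-section of a neck, at position $z$ along the axis, is due to vanish at time $T(z)=t+\Area/8\pi$. A Bryant soliton whose tip has scalar curvature $Q$ travels with speed $\sqrt Q$. At time $t$ the tip should be where $T(z)=t$, so $Q=T'(z)^{-2}$. If $T(z)\approx cz^k$ with $k$ odd, this gives the same value at times $t$ and $-t$.

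To justify this we take $z$ to be a solution of the heat equation. Then $\nabla^2z$ and $\Rc$ solve the same linear equation, so no gauge has to be constructed. The number $q$ in the approximation $\nabla^2z\approx q\Rc$ plays the role of the slope function in \cite{C1}. By the Gauss--Bonnet theorem, $T$ is nearly conserved even if the level spheres of $z$ are not round.

Section \ref{sec:eq} collects the equations. In Section \ref{sec:bar} we use barriers to show that $q$ is conserved along a neck until a cap arrives, and that the tip of the cap has curvature $q^{-2}$. In Section \ref{sec:asy} we find $T$ and $q$ near a cylindrical point. Section \ref{sec:match} matches these descriptions and proves Theorems \ref{main} and \ref{samerate}. Section \ref{sec:uni} proves Theorem \ref{unique}.

Several ideas come from elsewhere. Comparing a solution of the linearized flow with a multiple of $\Rc$ is an idea of Brendle \cite{B13,B20}. Our blow-up arguments for weighted norms, and our use of the Anderson--Chow estimate \cite{AC}, are modeled on \cite{BK}. The alternative between a neutral mode and faster decay goes back to work on semilinear heat equations \cite{FK,HV,MZ}; see \cite{SX} for mean curvature flow. The use of Gauss--Bonnet for areas under Ricci flow is Hamilton's \cite{H}.

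\section{Necks, Equations, and Initial Data}\label{sec:eq}

We write $\Box=\partial_t-\Delta$, and $a\pm b$ for a number within $b$ of $a$. A \emph{worldline} is an integral curve of $\partial_t$ in $\M$. The \emph{cylinder} is the flow $d\xi^2+2\tau g_{S^2}$, where $\tau>0$ is the time remaining to extinction. It has $R=1/\tau$.

\subsection{Necks}

A \emph{blow-up} at points $x_i$ is a smooth limit of the flows based at $x_i$ and rescaled by $R(x_i)$. We pass to subsequences without comment. We use the following facts.

\begin{enumerate}
\item[(F1)] On $\M_{\le1}$, $R$ is proper and bounded below, and $|\Rm|\le C(1+|R|)$. If $R(x_i)\to\infty$, there is a blow-up at $x_i$, and it is a $\kappa$-solution \cite[Section 5]{KL}. Hence $|\nabla^j\Rm|\le C_jR^{1+j/2}$ where $R$ is large. By these bounds and uniqueness \cite{CZ}, the convergence continues forward in time for as long as the limit exists.
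\item[(F2)] Such a limit is the cylinder, the Bryant soliton, or a compact solution of positive curvature \cite{P2,B20}. A compact solution becomes round in finite time. The $\mathbb Z_2$ quotient of the cylinder is excluded by our assumption on $\real P^2$.
\item[(F3)] If $\Rc\le2K$ on $B(x,K^{-1/2})$, then $\Box\,d(x,\cdot)\ge-C\sqrt K$ outside this ball, in the barrier sense. If the same curvature bound holds around $x'$, then $\frac d{dt}d(x,x')\ge-C\sqrt K$ \cite[Lemma 8.3]{P1}. We only use this inside relatively compact balls.
\end{enumerate}

A point is a \emph{$\delta$-neck point} if its time slice, rescaled by $R$, is $\delta$-close to the cylinder in the pointed smooth topology. Let $\lambda$ be the least eigenvalue of $\Rc/R$. By (F1) and (F2), points with $R\to\infty$ are $o(1)$-neck points if and only if $\lambda\to0$. At such points $\partial_t(1/R)=-1+o(1)$ and $|\nabla R|=o(R^{3/2})$. Overlapping necks and caps fit together into tubes and capped tubes \cite[Appendix]{MT}.

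\begin{lemma}\label{neck}
For each $\delta>0$ there is $\delta'>0$ with the following property. Let $x\in\M_t$, $t\le\frac12$, with $\tau=1/R(x)\in(0,\delta')$. Let $L\ge\sqrt\tau/\delta'$, and let $z$ be a smooth function on $B(x,L)$ with $|\nabla z|(x)=1$ and $L|\nabla^2z|\le\delta'$.
\begin{enumerate}
\item[(a)] On $B(x,L/2)$ we have $|\nabla z|=1\pm\delta$ and $|z-z(x)|=(1\pm\delta)d(x,\cdot)\pm5\sqrt\tau$. The component of the level set of $z$ through any point of this ball is a sphere of diameter at most $5\sqrt\tau$ and area $(1\pm\delta)8\pi\tau$.
\item[(b)] For $0\le u\le(1-\delta)\tau$, the worldline of $x$ reaches time $t+u$. The ball $B_{t+u}(x,L/4)$ is relatively compact and consists of $\delta$-neck points with $R=(1\pm\delta)/(\tau-u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a sequence of examples with $\delta'\to0$. Then $|\nabla z|\to1$ uniformly. The blow-up at $x$ has a parallel vector field, so it is the cylinder, and the level set through $x$ converges to a cross-section.

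Move this sphere along $\nabla z/|\nabla z|^2$, for $|z-z(x)|\le3L/4$. Its metric changes by a factor $1+o(1)$. By Gauss--Bonnet and the Gauss equation, each sphere so obtained has a point with $R\ge c/\tau$. The blow-up there again has a parallel vector field. So the sphere is asymptotically a cross-section of a cylinder, and its area gives $\tau R\to1$ on it. Since $R$ is proper, the motion is defined on the whole range. It sweeps out a compact tube containing $B(x,L/2)$, which proves (a).

By (F1), the blow-up at any sequence of points of the tube is the cylinder up to rescaled time $1-\delta$. Extend $z$ to be constant on worldlines. Its gradient is then at most $1+o(1)$ at time $t+u$. So $B_{t+u}(x,L/4)$ stays inside the tube, which proves (b).
\end{proof}

\subsection{Linear Equations}

Let $\Box_L=\partial_t-\Delta_L$ be the Lichnerowicz heat operator. If $\Box z=0$ and $H=\nabla^2z$, then
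$$\Box|\nabla z|^2=-2|H|^2,\qquad \Box_LH=0,\qquad \Box_L\Rc=0.$$
At $\delta$-neck points any symmetric two-tensor $S$ satisfies
\begin{equation}\label{crude}
\Box|S|\le(1+C\delta)R|S|+|\Box_LS|.
\end{equation}
If $\Box_LS=0$ and $R>0$, the Anderson--Chow estimate \cite{AC} says that
\begin{equation}\label{AC}
(\Box-2\nabla\log R\cdot\nabla)\frac{|S|}{R}\le0.
\end{equation}
We freely use interior estimates for these equations at the scale $R^{-1/2}$.

\begin{lemma}\label{heat}
Let $t_1<0$ and let $z_1\in C^\infty(M)$ satisfy $|\nabla z_1|\le\Lambda$ at time $t_1$. There is a solution of $\Box z=0$ on $\M_{[t_1,1]}$ with initial value $z_1$ and $|\nabla z|\le\Lambda$.
\end{lemma}

\begin{proof}
Perron's method on an exhaustion by relatively compact open sets gives a solution with $|z|\le\sup|z_1|$. Interior estimates give $|\nabla z|\le C(1+|R|)^{1/2}$. So for $\eps>0$ the subsolution $|\nabla z|-\eps(R-\inf R)$ tends to $-\infty$ outside compact sets. Apply the maximum principle and let $\eps\to0$.
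\end{proof}

Fix a smooth nondecreasing function $f$ on $[0,\infty)$, constant on $[0,1]$, with bounded derivatives and $1+r\le f(r)\le3+r$.

\begin{lemma}\label{super}
Let $d$ be the distance from a worldline. Let $\tau(t)>0$ satisfy $\tau'\le-\frac12$ and $\tau(t_1)=\tau_1$, and suppose $\Rc\le2/\tau$ where $d\le\sqrt\tau$. Let $\D=\Box+V\cdot\nabla$ with $|V|\le\tau^{-1/2}$. There are universal $C$ and $K\ge1$ such that
$$F(d/\sqrt{\tau_1})\,e^{-C\sqrt{\tau/\tau_1}}\quad(F=f,\ f^4,\ e^f)\qquad\text{and}\qquad \tau^{-1/4}e^{f(d/\sqrt\tau)/K}$$
are supersolutions of $\D$ for $t\ge t_1$.
\end{lemma}

\begin{proof}
By (F3), $\D d\ge-C'/\sqrt\tau$ where $d\ge\sqrt\tau$. Also $F'\ge0$ and $F'+|F''|\le C'F$. Consider $\D w/w$ for each function $w$. In the first case the two factors contribute at least $-C''/\sqrt{\tau\tau_1}$ and $C/(4\sqrt{\tau\tau_1})$. In the second they contribute at least $1/(8\tau)$ and $-C''/(K\tau)$.
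\end{proof}

\begin{lemma}\label{liouville}
Consider the cylinder for $\tau\ge1$.
\begin{enumerate}
\item[(a)] If $\Box_LS=0$ and $|S|\le C\tau^{-\beta}(1+|\xi|/\sqrt\tau)^4$ with $\beta>0$, then $S=(q_0+q_1\xi)\Rc$ for constants $q_0,q_1$.
\item[(b)] If $\Box z=0$ and $|\nabla z|\le C\tau^{1/4}(1+|\xi|/\sqrt\tau)$, then $z$ is an affine function of $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $S=q\Rc+S'$, with $S'$ pointwise orthogonal to $\Rc$. The equation splits, and gives $\Box q=0$ and $\Box|S'|\le0$. Start the heat equation at $\tau'$ and let $\tau'\to\infty$. This gives $|S'|=O(\tau'^{-\beta})$ on compact sets, so $S'=0$.

Let $\bar q$ be the mean of $q$ over the spheres. The first nonzero eigenvalue of a sphere is $1/\tau$. So the $L^2(g_{S^2})$ norm of $(q-\bar q)/\tau$ is a subsolution of the heat equation in $\xi$, and it vanishes for the same reason. Finally, $\bar q$ solves the heat equation in $\xi$, so $\bar q_{\xi\xi}=O(\tau'^{-\beta})$. This proves (a).

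For (b), apply (a) to $\nabla^2z$. The trace of a Hessian along a cross-section has mean zero, so $q_0=q_1=0$.
\end{proof}

\subsection{The Extinction Time}

Let $\Box z=0$, and consider a region foliated by level spheres of $z$. Define
$$T=t+\frac{\Area(\text{level sphere})}{8\pi}.$$
We regard $T$ either as a function on spacetime or as a function of $(z,t)$. Subscripts refer to the second meaning. Let $N=1/|\nabla z|$ and $\nu=N\nabla z$. The second fundamental form $\II$ is the tangential part of $NH$. Let $h=\tr\II$ and
$$G=h^2-|\II|^2-\Rc(\nu,\nu).$$
Since $\Rc(\nabla z)=\dv H-\nabla\tr H$, we have $|G|\le C(N^2|H|^2+N|\nabla H|)$.

\begin{lemma}
With integrals taken over the level sphere,
\begin{gather}
8\pi T_t=\int(G-hN\Delta z),\qquad 8\pi T_z=\int Nh,\label{T1}\\
8\pi T_{zz}=\int\bigl(N^2G+|\nabla^\top N|^2+hN\partial_\nu N\bigr).\label{T2}
\end{gather}
\end{lemma}

\begin{proof}
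The formulas for $T_z$ and $T_{zz}$ are the first and second variations of area. The level sphere moves with normal velocity $-N\Delta z$, so its area has time derivative
$$-\int\bigl(R-\Rc(\nu,\nu)+hN\Delta z\bigr).$$
By the Gauss equation, $R-\Rc(\nu,\nu)+G$ is twice the Gauss curvature. Its integral is $8\pi$.
\end{proof}

\subsection{Initial Data}

\begin{lemma}\label{ends}
As $x$ goes out an end of $\Omega$ and $t\to0$, $t\le0$, the point $(x,t)$ is an $o(1)$-neck point and
$$R(x,t)^{-1}=[1+o(1)]\bigl(R(x,0)^{-1}+|t|\bigr).$$
Every end is attached to a cylindrical point.
\end{lemma}

\begin{proof}
This is a form of the backward stability of necks in \cite{KL}. Along the end, $\lambda(x,0)\to0$ \cite[Sections 3 and 4.3]{P2}. Fix a small $\eps>0$. We claim that there is $R_\eps$ such that, for $x$ far out, $\lambda\le\eps$ along the backward worldline of $x$ until $R$ drops to $R_\eps$.

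If not, there are $x_i$ going out the end and $t_i<0$ with $\lambda(x_i,t_i)=\eps$, such that $\lambda\le\eps$ and $R\to\infty$ along $\{x_i\}\times[t_i,0]$. Along these segments $\partial_tR\ge R^2/2$. So the rescaled lengths $|t_i|R(x_i,t_i)$ converge to some $a\le2$. The blow-up at $(x_i,t_i)$ has positive curvature. If it is still smooth at time $a$, then $\lambda=0$ at the base point at that time, which is impossible. Otherwise it is compact and becomes round by time $a$, contradicting $\lambda\le\eps$.

This proves the claim. The formula follows by integrating $\partial_t(1/R)$. Any limit in $M$ of points going out the end is then a cylindrical point, and the end is attached to it.
\end{proof}

\section{Barriers}\label{sec:bar}

\subsection{Barriers along a Neck}

The next theorem follows a worldline from a time at which $H$ is close to $q\Rc$. It may be applied across $t=0$. The parameter $\bar q$ sets the scale of the error, and is usually $|q|$.

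\begin{theorem}\label{transport}
Given $\Lambda$, there is $C$ such that the following holds for all sufficiently small $\omega_*>0$. Let $z$ solve $\Box z=0$ on $\M_{[t_1,1]}$, $t_1<0$, with $|\nabla z|\le\Lambda$. Let $x\in M$, and suppose
$$\tau_1=1/R(x,t_1)\in(0,\omega_*),\qquad |q|\le\bar q,\qquad 0<\omega_1=\bar q/\sqrt{\tau_1}<\omega_*,\qquad \eps\le\tfrac1{100}.$$
Suppose that at time $t_1$ we have $|\nabla z|(x)=1\pm\eps$ and
\begin{equation}\label{hyp}
|\Rc|\le\frac2{\tau_1},\qquad |H-q\Rc|\le\frac{\eps\bar q}{\tau_1}\Bigl(1+\frac{d(x,\cdot)}{\sqrt{\tau_1}}\Bigr)^4\qquad\text{on }B\bigl(x,\omega_1^{-1/10}\sqrt{\tau_1}\bigr).
\end{equation}
Put $\tau=1/R(x,t)$ and $\omega=\bar q/\sqrt\tau$. Then the worldline of $x$ exists, with $\partial_tR>0$, up to an \emph{exit time} $t_e$ at which $\omega=\omega_*$. For $t\in[t_1,t_e]$:
\begin{enumerate}
\item[(a)] $(x,t)$ is a $\delta$-neck point and $T(x,t)-t=(1\pm\delta)\tau$, where $\delta\to0$ as $(\omega,\tau_1)\to0$.
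\item[(b)] $|H-q\Rc|\le C(\eps+\sqrt\omega)\bar q/\tau$ on $B_t(x,20\sqrt\tau)$.
\item[(c)] $|\nabla z|(x,t)=1\pm(\eps+C\omega)$.
\item[(d)] $T(x,t)=T(x,t_1)\pm C\bar q\sqrt{\tau_1}$. In particular, $t_e=T(x,t_1)\pm C\omega_*^{-1}\bar q\sqrt{\tau_1}$.
\end{enumerate}
\end{theorem}

\begin{proof}
With $K$ from Lemma \ref{super}, put $\ell=\frac K{10}\sqrt\tau\log(1/\omega)$. Let $[t_1,t_2]$ be an interval on which the worldline exists and
\begin{equation}\label{boot}
\omega\le\omega_*,\qquad |\nabla z|(x,t)=1\pm\tfrac1{10},\qquad \sqrt\tau|H|\le\sqrt\omega\ \text{ on }B_t(x,\ell).
\end{equation}
At time $t_1$ these hold strictly, and the last holds even on $B(x,100\ell)$. We will improve the last two conditions.

\textbf{The geometry of a larger ball.} The quantity $\ell|H|\le\frac K{10}\sqrt\omega\log(1/\omega)$ is small. So Lemma \ref{neck} applies with $L=\ell$. It gives (a), and shows that $\tau'$ is close to $-1$.

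Given $t\in[t_1,t_2]$, apply Lemma \ref{neck}(b) at the earlier time when $\tau$ was $10^4$ times larger. At that time $\ell$ was at least $100$ times larger. If there is no such time, apply it at $t_1$ with $L=100\ell$. We find that $B_t(x,25\ell)$ is relatively compact and consists of neck points with $\tau R$ close to $1$. Interior estimates and $|\nabla z|\le\Lambda$ then give $\sqrt\tau|H|\le C$ on $B_t(x,20\ell)$. For $t$ near $t_1$ this also uses the initial bound on $H$.

\textbf{Comparison.} Let $d=d_t(x,\cdot)$. On $\{d\le20\ell\}$, Lemma \ref{super} applies to the operator in \eqref{AC}. So
$$w=C_1\eps\bar q\,f(d/\sqrt{\tau_1})^4e^{-C\sqrt{\tau/\tau_1}}+\bar q\sqrt\omega\,e^{f(d/\sqrt\tau)/K}$$
is a supersolution. For large $C_1$ it dominates $|H-q\Rc|/R$ at time $t_1$. Where $d=20\ell$, we have $|H-q\Rc|/R\le C\sqrt\tau$, whereas $w\ge\bar q\omega^{-3/2}=\omega^{-1/2}\sqrt\tau$. Therefore $|H-q\Rc|\le wR$ throughout. This proves (b). On $B_t(x,\ell)$ it gives $\sqrt\tau|H|\le C\omega\log^4(1/\omega)$, which improves the last condition of \eqref{boot}.

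\textbf{Integration along the worldline.} By (b) and interior estimates, on $B_t(x,10\sqrt\tau)$ we have
$$|H|\le\frac{C\bar q}\tau,\qquad |\nabla H|\le\frac{C\bar q}{\tau\sqrt{\min(\tau,t-t_1)}}.$$
Along the worldline, $\bigl|\partial_t|\nabla z|^2\bigr|\le C(|\nabla H|+|H|^2)$. By \eqref{T1},
$$\Bigl|\frac d{dt}T(x,t)\Bigr|=|T_t+T_z\Delta z|\le C\tau(|\nabla H|+|H|^2).$$
Integration gives (c) and the first formula of (d). The constants do not depend on $\omega_*$, so (c) improves the second condition of \eqref{boot}.

Since $R$ is proper, \eqref{boot} therefore persists until $\omega=\omega_*$. At that time $\tau=\bar q^2/\omega_*^2\le\omega_*^{-1}\bar q\sqrt{\tau_1}$, which gives the formula for $t_e$.
\end{proof}

\subsection{The Inner Region}

\begin{lemma}\label{tip}
Fix $\Lambda$ and $\omega_*$. Consider a sequence of applications of Theorem \ref{transport} with $\bar q=|q|$ and $\eps,\omega_1,\tau_1\to0$. Rescale $\M$ by $q^{-2}$ about $(x,t_e)$. If the limit is noncompact, it is the Bryant soliton whose tip has scalar curvature $1$.
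\end{lemma}

\begin{proof}
The base point has rescaled curvature $\omega_*^2$, so the limit is a $\kappa$-solution. The functions $(z-z(x,t_e))/q$ converge to an ancient solution $z$ of the heat equation with bounded gradient. Follow the base worldline as $t\to-\infty$. By Theorem \ref{transport} its points are $o(1)$-neck points, $R\to0$, $|\nabla z|\to1$, and
\begin{equation}\label{HRc}
H=\Rc+o(R).
\end{equation}
By interior estimates, \eqref{HRc} may be differentiated, with each derivative costing a factor $R^{1/2}$. In particular $H\not\equiv0$, so the limit is not the cylinder, by Lemma \ref{liouville}(b). Hence it is a Bryant soliton. Write $\Rc=\nabla^2\phi$, so that $R+|\nabla\phi|^2$ is the scalar curvature of the tip.

The variation of $R$ under $\Lie_{\nabla z}g=2H$ is
$$\langle\nabla z,\nabla R\rangle=2\bigl(\dv\dv H-\Delta\tr H-\langle H,\Rc\rangle\bigr).$$
By \eqref{HRc}, this equals $-[1+o(1)]R^2$ along the worldline. The same holds with $\phi$ in place of $z$. The vectors $\nabla R$ and $\nabla\phi$ are radial, and $\nabla z$ is asymptotically radial by Lemma \ref{liouville}(b). Hence $|\nabla\phi|/|\nabla z|\to1$, and $R+|\nabla\phi|^2=1$.
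\end{proof}

\section{Asymptotics Near a Cylindrical Point}\label{sec:asy}

In this section $p$ is a cylindrical point and $t<0$. We put
$$s=-\log|t|,\qquad y=d_t(p,\cdot)/\sqrt{|t|}.$$
All statements are for $t$ close to $0$.

\subsection{The Axial Coordinate}

\begin{lemma}\label{coord}
There is a solution $z$ as in Lemma \ref{heat} such that $n(t)=|\nabla z|(p,t)$ is positive and
\begin{equation}\label{grad}
|\nabla z|\le Cn(t)(1+y)\quad\text{on }M.
\end{equation}
In blow-ups at $p$, the function
$$\xi=\frac{z-z(p,t)}{n(t)\sqrt{|t|}}$$
converges to the axial coordinate of the cylinder. Moreover $n(\tau t)/n(t)\to1$ for each $\tau>0$.
\end{lemma}

\begin{proof}
Take $t_1$ close to $0$. Start $z$ from a $1$-Lipschitz function which approximates the axial coordinate on a long neck around $p$. Let $D(t)=\sup_M|\nabla z|/(1+y)$. Since $|\nabla z|$ is a subsolution, Lemma \ref{super} gives
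\begin{equation}\label{grad2}
|\nabla z|(\cdot,t')\le CD(t)\bigl(1+d_{t'}(p,\cdot)/\sqrt{|t|}\bigr),\qquad t\le t'<0.
\end{equation}

Consider a solution on the cylinder, for $0<\tau<1$, with $|\nabla z|\le C(1+|\xi|)$. Its mean over the spheres solves the heat equation in $\xi$, and so is smooth up to $\tau=0$. The remainder is locally $O(\tau)$, by the eigenvalue argument in Lemma \ref{liouville}, and its gradient is $O(\sqrt\tau)$. So for some constant $a$ we have $|\nabla z|=a\pm C(|\xi|+\sqrt\tau)$ when $|\xi|\le1$ and $\tau\le\frac12$.

Fix a small $\theta$. Put $t_j=\theta^{j-1}t_1$, $D_j=D(t_j)$ and $n_j=n(t_j)$. If $t_1$ is close enough to $0$, compactness gives
$$D_{j+1}\le n_{j+1}+C\sqrt\theta D_j,\qquad n(t)=n_{j+1}\pm C\sqrt\theta D_j\quad(t_{j+1}\le t\le t_{j+2}),$$
with $C$ independent of $\theta$. In the first inequality we used \eqref{grad2} where $y\ge\theta^{-1/2}$. The condition $n_{j+1}\ge D_j/2$ holds for $j=1$, and these inequalities pass it from $j$ to $j+1$. With \eqref{grad2}, this proves \eqref{grad}.

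We also get $n_{j+2}\ge n_{j+1}/2$, so $n(\tau t)\le C\tau^{1/4}n(t)$ for $\tau\ge1$. The remaining claims now follow from Lemma \ref{liouville}(b).
\end{proof}

\subsection{Parabolic Region}

We measure the distance from the cylinder by $\eta=\sqrt{|t|}\,|H|/n(t)$. Fix a large $s_1$ and put
$$\sigma_0(s)=\sup_M\frac{\min\{\eta,(1+y)^{-2}\}}{(1+y)^4},\qquad \sigma(s)=\max_{s_1\le s'\le s}e^{-(s-s')/4}\sigma_0(s'),\qquad A=\sigma^{-1/6}.$$
The functions $\sigma_0$ and $\sigma$ are positive and continuous. They tend to zero by Lemma \ref{coord}. By definition,
\begin{equation}\label{sig}
\sigma(s')\le e^{(s-s')/4}\sigma(s)\ \text{ for }s'\le s,\qquad \eta\le\sigma(1+y)^4\le A^{-2}\ \text{ where }1+y<A.
\end{equation}
So Lemma \ref{neck} applies to $z/n$, with $L=(A-1)\sqrt{|t|}$ and $\delta=o(1)$. The tube $|\xi|\le A/5$ consists of necks, and on it $|t|R\to1$ and $nN\to1$. By \eqref{sig} and interior estimates, on this tube we also have
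\begin{equation}\label{Hb}
\sqrt{|t|}\,|H|+|t||\nabla H|\le Cn\sigma(1+|\xi|)^4.
\end{equation}

Put $v(\xi,s)=T/|t|$. Let $d\mu=(4\pi)^{-1/2}e^{-\xi^2/4}d\xi$, and define
$$b_0=\int_{|\xi|\le A/10}v_\xi\,d\mu,\qquad b_1=\frac12\int_{|\xi|\le A/10}\xi v_\xi\,d\mu,\qquad B=|b_0|+|b_1|.$$
By \eqref{T1} and \eqref{Hb}, $|v_\xi|\le C\sigma(1+|\xi|)^4$, so $B\le C\sigma$.

\begin{lemma}\label{modes}
Locally uniformly in $\xi$, and with all rescaled derivatives,
\begin{equation}\label{loc}
\sqrt{|t|}\,H/n=(b_0+b_1\xi)|t|\Rc+o(\sigma),\qquad v_\xi=b_0+b_1\xi+o(\sigma).
\end{equation}
There is $C_0$ such that $\sigma(s)\le C_0B(s)$ whenever $s$ is large and $\sigma_0(s)=\sigma(s)$.
\end{lemma}

\begin{proof}
Blow up at $(p,t_i)$, $t_i\to0$, and normalize $H$ by $n(t_i)\sigma(s_i)$. By \eqref{sig}, Lemma \ref{liouville}(a) applies to the limit, with $\beta=\frac14$. By \eqref{T1}, $v_\xi/\sigma\to q_0+q_1\xi$. Dominated convergence gives $b_j/\sigma\to q_j$. This proves \eqref{loc}.

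Next we show that large values of $y$ contribute at most $\sigma/2$ to $\sigma_0$. Fix a large $J$. Let $t_-=e^Jt$, let $\sigma_-$ and $A_-$ be the values at that time, and put $r=d_{t'}(p,\cdot)/\sqrt{|t_-|}$. By Lemma \ref{neck}(b), the region
$$\{r\le A_-/5,\ t_-\le t'\le t\}$$
consists of necks with $|t'|R\to1$. By \eqref{crude}, the function $u=(t'/t_-)^2\sqrt{|t_-|}\,|H|/n(t_-)$ is a subsolution of the heat equation there. Initially $u\le\sigma_-(1+r)^4$. On the lateral boundary $u\le C_JA_-$, by \eqref{grad} and interior estimates. Lemma \ref{super} gives
$$u\le C\sigma_-(1+r)^4+C_JA_-e^{r-A_-/5},$$
with $C$ independent of $J$. For $r\le A_-/10$ and large $s$, the second term is at most $\sigma_-$.

At time $t$ we have $r=e^{-J/2}y$. Also $\sigma_-\le e^{J/4}\sigma$. So for $1\le r\le A_-/10$,
$$\eta\le Ce^{3J/2}\sigma_-r^4\le Ce^{-J/4}\sigma y^4.$$
For $r\ge A_-/10$ we have instead $(1+y)^{-6}\le10^6e^{-3J}\sigma_-$. If $J$ is large, it follows from this and \eqref{loc} that
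$$\sigma_0\le\max\Bigl\{\frac\sigma2,\ \sup_{y\le e^{J/2}}\eta\Bigr\}\le\max\Bigl\{\frac\sigma2,\ C_JB+o(\sigma)\Bigr\}.$$
This proves the last claim.
\end{proof}

\begin{theorem}\label{dich}
Either $\sigma=O(|t|^{1/4})$, or
\begin{equation}\label{neutral}
b_1=\frac{1+o(1)}{2s},\qquad b_0=o(1/s),\qquad \sigma=O(1/s),\qquad v(0,s)=O(1/s).
\end{equation}
\end{theorem}

\begin{proof}
\textbf{The equation for $v$.} From \eqref{T1}, \eqref{T2} and $N\Delta z=h+NH(\nu,\nu)$,
\begin{equation}\label{Teq}
8\pi(T_t-n^2T_{zz})=\int\Bigl(-h^2+(1-n^2N^2)G-hNH(\nu,\nu)-n^2|\nabla^\top N|^2-n^2hN\partial_\nu N\Bigr).
\end{equation}
The chain rule gives $n^2T_{zz}=v_{\xi\xi}$ and
$$T_t=v_s+\tfrac12\xi v_\xi-v-(a_0+a_1\xi)v_\xi,\qquad a_0=\frac{\sqrt{|t|}\,\Delta z(p,t)}{n},\quad a_1=\frac{|t|n'}n.$$
Here $nn'=\dv(H(\nabla z))-|H|^2$ at $p$, and $\nabla N=-N^2H(\nu)$. So \eqref{Hb} gives $a_0,a_1=O(\sigma)$ and $|1-nN|\le C\sigma(1+|\xi|)^5$. Therefore
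\begin{equation}\label{veq}
v_s=v_{\xi\xi}-\tfrac12\xi v_\xi+v-v_\xi^2+E,\qquad |E|\le C\sigma^2(1+|\xi|)^{10}.
\end{equation}

Suppose that $b_0=o(\sigma)$. Then $E=o(\sigma^2)$ locally uniformly. Indeed, by \eqref{loc}, the rescaled tensor $H(\nu)/n$ and its derivatives are $o(\sigma)$. Hence $a_0,a_1=o(\sigma)$, and every term of \eqref{Teq} after the first contributes $o(\sigma^2)$. The first contributes $-v_\xi^2+o(\sigma^2)$.

\textbf{The two leading modes.} Differentiate \eqref{veq} in $\xi$ and integrate against $d\mu$ and $\xi\,d\mu$. On the interval $[s-1,s]$, use one cutoff function, equal to $1$ for $|\xi|\le A(s)/10$ and supported in $|\xi|\le A(s)/6$. Errors from the cutoff are $O(e^{-cA(s)^2})$. For $0\le u\le1$ we get
\begin{equation}\label{ode}
b_0(s)=e^{u/2}b_0(s-u)+O(\sigma(s)^2),\qquad b_1(s)=b_1(s-u)+O(\sigma(s)^2).
\end{equation}

On an interval where $\sigma_0<\sigma$, the function $e^{s/4}\sigma$ is constant. If $\sigma_0<\sigma$ for all large $s$, the first alternative holds. Otherwise let $s'$ be the last time, not after $s$, at which $\sigma_0=\sigma$. Then $s'\to\infty$ with $s$. By \eqref{ode} and Lemma \ref{modes},
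$$B(s)\ge B(s')-C\sigma(s')^2\ge\frac{\sigma(s')}{2C_0}\ge\frac{\sigma(s)}{2C_0}.$$
So $\sigma$ and $B$ are comparable.

If $|b_0|\ge\eps|b_1|$ at a sufficiently late time $s$, then by \eqref{ode} this persists at $s+1,s+2,\dots$, and $|b_0|$ grows geometrically. This contradicts $\sigma\to0$. So $b_0=o(b_1)$.

We may now evaluate the quadratic term in \eqref{veq}, using \eqref{loc} and $\int\xi^2d\mu=2$. The result is
$$b_1(s)=b_1(s-1)-[2+o(1)]\,b_1(s)^2.$$
Hence $1/b_1=[2+o(1)]s$. Finally, $\frac d{dt}T(p,t)=O(\sigma)$ by \eqref{T1}, and $T(p,t)\to0$. So $v(0,s)=O(1/s)$.
\end{proof}

\subsection{Intermediate Region}

In this subsection we assume $\sigma=O(|t|^{1/4})$. Since $a_0,a_1=O(\sigma)$, the function $n(t)$ has a positive limit, and $z(p,t)$ converges. We normalize so that $n(t)\to1$ and $z(p,t)=O(|t|^{3/4})$. Define
$$\gamma_*=\inf\bigl\{\gamma\in(0,\tfrac12):\ |H|=O(|t|^{-\gamma})\text{ on }B_t(p,|t|^\gamma)\bigr\}.$$
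By \eqref{sig}, $\gamma_*\le\frac12-\frac1{30}$. For $\gamma\in(\gamma_*,\frac12)$, let $W_\gamma$ be the region whose time slices are the components of $\{|z|\le|t|^\gamma\}$ containing $p$. By Lemma \ref{neck} it consists of $o(1)$-neck points, and
\begin{equation}\label{W}
|t|R\to1,\qquad |\nabla z|\to1,\qquad T=o(|t|)\qquad\text{on }W_\gamma.
\end{equation}
If $\gamma_*=0$, then $p$ has infinite order. We therefore assume $\gamma_*>0$.

Below, $\gamma'$ denotes a number in $(\gamma_*,\gamma)$. The region $W_{\gamma'}$ contains arbitrarily large rescaled backward parabolic neighborhoods of the points of $W_\gamma$.

The metric need not be symmetric. The next lemma shows that it is nevertheless smooth along the axis at the scale $|t|^{\gamma_*}$, which is much longer than the radius of the neck. Let $X=\nabla z$ and $H_m=\Lie_X^mg$, so that $H_1=2H$.

\begin{lemma}\label{smooth}
For $\gamma\in(\gamma_*,\frac12)$, $m\ge1$ and $j\ge0$, we have $|\nabla^jH_m|=O(|t|^{-m\gamma-j/2})$ on $W_\gamma$.
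\end{lemma}

\begin{proof}
Interior estimates for $z$ give $|\nabla^jH_m|=O(|t|^{-(m+j)/2})$. So we may define $\beta_m$ as the infimum of those $\beta\ge0$ for which $|H_m|=O(|t|^{-m\gamma_*-\beta})$ on every $W_\gamma$. Interpolating with the preceding bound on balls of radius $\sqrt{|t|}$, we get
\begin{equation}\label{interp}
|\nabla^jH_m|=O(|t|^{-m\gamma_*-\beta_m-j/2-\eps})\qquad\text{for all }\eps>0.
\end{equation}
We know that $\beta_1=0$, and must show that all $\beta_m$ vanish.

\textbf{Convexity.} Let $\varphi_u$ be the flow of $X$ at a fixed time. For $|u|\le|t|^\gamma$ it maps $W_\gamma$ into $W_{\gamma'}$, and changes the metric by a factor $1+o(1)$. The $u$-derivatives of $\varphi_u^*H_m$ are $\varphi_u^*H_{m+1}$ and $\varphi_u^*H_{m+2}$. So Landau's inequality gives
$$\sup_{W_\gamma}|H_{m+1}|\le C|t|^{-\gamma}\sup_{W_{\gamma'}}|H_m|+C\Bigl(\sup_{W_{\gamma'}}|H_m|\ \sup_{W_{\gamma'}}|H_{m+2}|\Bigr)^{1/2}$$
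on each time slice. Letting $\gamma\searrow\gamma_*$, we get
$$\beta_{m+1}\le\max\{\beta_m,\tfrac12(\beta_m+\beta_{m+2})\}.$$
Thus, once an increment of $(\beta_m)$ is positive, the later increments do not decrease. Since $\beta_1=0$ and $\beta_m\ge0$, the sequence is nondecreasing and convex. In particular $\beta_a+\beta_b\le\beta_{a+b-1}$.

\textbf{Boundedness.} We have $\partial_tX=2\dv H-\nabla\tr H$. The commutator $[\Lie_X,\Delta_L]$ is the variation of $\Delta_L$ in the direction $H_1$. Therefore
$$\Box_L\Lie_XS-\Lie_X\Box_LS=H_1*\nabla^2S+\nabla H_1*\nabla S+\nabla^2H_1*S+\Rm*H_1*S.$$
Also $[\Lie_X,\nabla]S=\nabla H_1*S$ and $\Lie_X\Rm=\nabla^2H_1*g+\Rm*H_1$. By induction, $\Box_LH_m$ is a sum of terms
$$\nabla^{j_1}H_{m_1}*\dots*\nabla^{j_r}H_{m_r}\qquad\text{and}\qquad \Rm*H_{m_1}*\dots*H_{m_r},$$
with $r\ge2$, $\sum m_i=m$ and $\sum j_i=2$. In each term $\sum\beta_{m_i}\le\beta_{m-1}$.

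Let $\alpha>\max\{2,m\gamma_*+\beta_{m-1}\}$. By \eqref{crude} and \eqref{interp},
$$\Box|H_m|\le\frac2{|t|}|H_m|+C|t|^{-\alpha-1}\qquad\text{on }W_{\gamma'}.$$
For an integer $l$, put $w=|t|^{-\alpha}(1+z^2|t|^{-2\gamma})^l$. Because $\gamma<\frac12$, we have $\Box w\ge(\alpha-o(1))w/|t|$. If $l$ is large, then $w\ge|t|^{-m/2}$ on the lateral boundary of $W_{\gamma'}$. The maximum principle gives $|H_m|\le Cw$, so $|H_m|=O(|t|^{-\alpha})$ on $W_\gamma$.

Hence $\beta_m\le\max\{2,\beta_{m-1}\}$, and the sequence is bounded. A bounded nondecreasing convex sequence is constant.
\end{proof}

\begin{lemma}\label{taylor}
There is a polynomial $P$ such that, for all $\gamma>\gamma_*$ close to $\gamma_*$,
$$T=P(z)+O(|t|^{3/2-\gamma}),\qquad T_z=P'(z)+O(|t|^{3/2-2\gamma})\qquad\text{on }W_\gamma.$$
\end{lemma}

\begin{proof}
The integrand for $T_t$ in \eqref{T1} is a sum of contractions of $\nabla H_1$ or $H_1*H_1$ with copies of $X$, times powers of $N$. For any function $F$,
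$$\partial_z\int F=\int(N^2XF+NhF).$$
Since $\Lie_XX=0$ and $X(N^{-2})=H_1(X,X)$, each $z$-derivative raises the sum of the indices of the factors $H_i$ by one. The spheres have area $O(|t|)$. So Lemma \ref{smooth} gives
$$\partial_z^mT_t=O(|t|^{1/2-(m+1)\gamma}).$$

Let $m_*$ be the least integer with $(m_*+1)\gamma_*\ge\frac32$. Take $\gamma$ so close to $\gamma_*$ that $m_*\gamma<\frac32$, and integrate in $t$ with $z$ fixed. For $m<m_*$, the derivative $\partial_z^mT(0,t)$ converges, with error $O(|t|^{3/2-(m+1)\gamma})$. Also $\partial_z^{m_*}T=O(|t|^{3/2-(m_*+1)\gamma})$ on $W_\gamma$. Now apply Taylor's theorem.
\end{proof}

\begin{lemma}\label{slope}
Let $\beta>0$ and $w=|t|^{-\beta}(1+z^2|t|^{-2\gamma})^l$. If $|T_z|\le C|t|w$ on $W_{\gamma'}$ for some $l$, then
$$H=T_z\Rc+o(|t|^{-\beta})\qquad\text{on }W_\gamma.$$
\end{lemma}

\begin{proof}
Fix $\gamma''\in(\gamma',\gamma)$. Increase $l$ so that $w\ge|t|^{-1/2}$ on $W_{\gamma'}\setminus W_{\gamma''}$. Then $|H|/w$ is bounded on this set.

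Suppose that $|H|/w$ is unbounded on $W_{\gamma'}$. Choose $(x_i,t_i)$ at which it tends to infinity and is maximal among times up to $t_i$. These points lie in $W_{\gamma''}$. Blow up there, and normalize $H$ to have norm $1$ at the base point. Since $\gamma<\frac12$, the limit satisfies $|S|\le\tau^{-\beta}$. By Lemma \ref{liouville}(a), $S=q_0\Rc$. By \eqref{T1}, $q_0$ is the limit of $T_z/(|t||H|)$ at $(x_i,t_i)$, which is zero. This is a contradiction.

So $|H|\le Cw$. The same blow-up, at any sequence in $W_\gamma$ and with $H$ normalized by $|t_i|^{-\beta}$, gives the lemma.
\end{proof}

\begin{theorem}\label{order}
We have $\gamma_*=1/k$ for an integer $k\ge3$, and $P(z)=cz^k+O(z^{k+1})$ with $c\ne0$. For $\gamma>1/k$ close to $1/k$, on $W_\gamma$,
\begin{equation}\label{prof}
T=cz^k+o(|t|^{k\gamma}),\qquad H=kcz^{k-1}\Rc+o(|t|^{(k-1)\gamma-1}).
\end{equation}
\end{theorem}

\begin{proof}
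Let $k\le\infty$ be the order of vanishing of $P$ at $0$. By \eqref{W} and Lemma \ref{taylor}, $k\gamma_*\ge1$. Suppose $k\gamma_*>1$. We will contradict the definition of $\gamma_*$.

Fix $a>0$ with $2a<\min\{k\gamma_*-1,\ \gamma_*,\ \frac12-\gamma_*\}$. For $\gamma$ close to $\gamma_*$, Lemma \ref{taylor} gives $T=O(|t|^{1+2a})$ and $T_z=O(|t|^{1-\gamma_*+2a})$ on $W_\gamma$. By Lemma \ref{slope}, $|H|=O(|t|^{-\gamma_*+2a})$ there. Fix such a $\gamma$ with $\gamma<(1+a)\gamma_*$.

Given $t$, define $t_1<t$ by $|t|=|t_1|^{1+a}$. Theorem \ref{transport} applies at each $x$ with $d_{t_1}(p,x)\le|t_1|^\gamma/2$, with $q=0$ and $\bar q=|t_1|^{1-\gamma_*+a}$. By part (d), both $t_e$ and $T(x,\cdot)$ are $O(|t_1|^{1+2a})=o(|t|)$. So $t<t_e$, and $R(x,t')\le2/|t'|$ for $t_1\le t'\le t$. By part (b),
$$|H|(x,t)\le C\bar q/|t|=C|t_1|^{-\gamma_*}.$$
By (F3), the distance from $x$ to $p$ decreases by at most $C\sqrt{|t_1|}$ during $[t_1,t]$. So these points $x$ cover $B_t(p,|t_1|^\gamma/4)$.

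Choose $\gamma_1$ with $\gamma/(1+a)<\gamma_1<\gamma_*$. We have shown that $|H|=O(|t|^{-\gamma_1})$ on $B_t(p,|t|^{\gamma_1})$. This is the desired contradiction.

Thus $k\gamma_*=1$, and $k\ge3$ because $\gamma_*<\frac12$. Since $k>2$, the errors in Lemma \ref{taylor} are $o(|t|^{k\gamma})$ and $o(|t|^{(k-1)\gamma})$, even on $W_{\gamma'}$, if $\gamma$ is close to $1/k$. Lemma \ref{slope}, with $\beta=1-(k-1)\gamma$, now gives \eqref{prof}.
\end{proof}

\section{Matching the Regions}\label{sec:match}

\subsection{Points of Finite Order}

\begin{proof}[Proof (of Theorem \ref{main})]
The first claim is in Lemma \ref{ends}. Let $p$ have finite order. If \eqref{neutral} holds, put $k=2$ and $c=1$. Otherwise take $k$ and $c$ from Theorem \ref{order}.

\textbf{A family of worldlines.} Fix a side of $p$, that is, a sign of $\xi$. For $u<0$ near $0$ we choose a point $x(u)\in M$ on this side, and numbers $q(u)$ and $\Theta(u)$, all continuous in $u$.

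If $k\ge3$, take $x(u)$ on the sphere $z=\zeta=\pm|u|^\gamma/2$ at time $u$. Put
$$q=kc\zeta^{k-1},\qquad \Theta=c\zeta^k.$$
For $\gamma$ close to $1/k$, the ball in \eqref{hyp} has radius $o(|u|^\gamma)$. So \eqref{prof} gives \eqref{hyp} at time $u$, with $\bar q=|q|$ and $\eps\to0$.

If $k=2$, write $s=-\log|u|$. Choose a continuous $Y(u)\to\infty$, with $Y\le\log s$. By \eqref{loc} and \eqref{neutral}, we may let it grow so slowly that on $|\xi|\le2Y$, at time $u$,
$$\sqrt{|u|}\,H/n=\frac\xi{2s}|u|\Rc+O(1/s),\qquad v_\xi=\frac\xi{2s}+O(1/s).$$
Take $x(u)$ on the sphere $\xi=\pm Y$, and put
$$q=\pm\frac{Y\sqrt{|u|}}{2s},\qquad \Theta=\frac{Y^2|u|}{4s}.$$
Use Lemma \ref{heat} to restart $z$ at time $u$, from a $2$-Lipschitz function equal to $\sqrt{|u|}\,\xi$ on the tube $|\xi|\le A/20$. This tube contains the ball in \eqref{hyp}, since $A\ge c's^{1/6}$. Using \eqref{Hb} where $|\xi|\ge2Y$, we get \eqref{hyp} with $\bar q=|q|$ and $\eps=C/Y$.

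In both cases $\omega_1\to0$, the sign of $\Theta$ is that of $c(\pm1)^k$, and
$$T(x(u),u)=[1+o(1)]\Theta,\quad |q|\sqrt{|u|}=o(|\Theta|),\quad \Theta=o(|u|),\quad q^{-2}=[1+o(1)]Q(\Theta).$$
Fix a small $\omega_*$, and apply Theorem \ref{transport} for $u\in[u_*,0)$. The exit time $t_e(u)$ is the first time at which $R=\omega_*^2q^{-2}$ on the worldline. It is continuous in $u$, since $\partial_tR>0$. As $u\to0$,
\begin{equation}\label{exit}
t_e=[1+o(1)]\Theta,\qquad q^{-2}=[1+o(1)]Q(t_e).
\end{equation}
For $u\le t\le t_e(u)$, the point $(x(u),t)$ is a $\delta$-neck point, with
\begin{equation}\label{Ralong}
R\le\omega_*^2q^{-2},\qquad 1/R=(1\pm\delta)\bigl([1+o(1)]\Theta-t\bigr).
\end{equation}

\textbf{A side with $\Theta>0$, up to the singular time.} All the worldlines reach time $0$. The necks around them form an end of $\Omega$. It is attached to $p$, because $d_t(p,x(t))\to0$. We may take $\Sigma$ to be the central sphere of the neck around $(x(u_*),0)$, since another cross-section changes $D_t$ only by a region of bounded curvature.

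For $t<0$, consider the necks around $x(u)$, $u\in[u_*,t]$, together with the neck from $x(t)$ to $p$. They form a tube from $\Sigma$ to $p$. Since $q^2=o(\Theta)$, the number $\delta$ in \eqref{Ralong} tends to zero with $u$, uniformly for $t\le0$. So the maximum of $R$ on this tube is $[1+o(1)]/|t|$.

\textbf{A side with $\Theta>0$, after the singular time.} For small $t>0$, let $u_1$ be the least parameter with $t_e(u_1)=t$. Then $u_1\to0$ as $t\searrow0$. For $u\in[u_*,u_1]$ we have $t_e(u)\ge t$. So these worldlines reach time $t$, and form a curve of neck points in $\M_t$. By \eqref{exit} and \eqref{Ralong}, $R\le2\omega_*^2Q(t)$ on this curve.

The curve joins $x(u_1)$ to a point of bounded curvature. Hence every blow-up at $(x(u_1),t)$ is noncompact. By Lemma \ref{tip} it is the Bryant soliton, and the curvature of the tip in $\M_t$ is
$$[1+o(1)]\,q(u_1)^{-2}=[1+o(1)]\,Q(t).$$
This cap and the necks along the curve form a capped tube, in which $\Sigma$ bounds a compact ball. The ball contains $x(u_1)$, so it lies on the side of the end, and it is $D_t$. Its maximal curvature is attained in the cap. This proves the claims for $t>0$.

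\textbf{A side with $\Theta<0$.} For $t<0$ near $0$ we have $t_e(u_*)<t<t_e(t)$. Let $u_1$ be the greatest parameter in $[u_*,t]$ with $t_e(u_1)=t$. Again $u_1\to0$. The points $x(u)$, $u\in[u_1,t]$, form a curve of neck points at time $t$. On it $R\le8\omega_*^2Q(t)$ if $|\Theta|\ge|t|/2$, and $R\le3/|t|=o(Q(t))$ otherwise.

The curve connects $x(u_1)$ to the neck around $p$, where $R=o(Q(t))$. So the blow-ups at $(x(u_1),t)$ are noncompact, and Lemma \ref{tip} applies again. This side of $p$ is therefore a capped tube with maximal curvature $[1+o(1)]Q(t)$. Its curvature tends to infinity uniformly.

Its diameter also tends to zero. Indeed, $k\ge3$ here, so a single function $z$ serves for all $u$. Along each worldline it changes by at most $\int|\Delta z|\,dt\le C|q|\log(1/\omega_1)\to0$. By Theorem \ref{transport}(c), $|\nabla z|$ is close to $1$ on the necks of the tube. So the length of the tube is controlled by the oscillation of $z$.

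\textbf{Conclusion.} Let $V\subset M$ be the region around $p$ bounded by the spheres $\Sigma$ of the sides with $\Theta>0$. For $t$ near $0$ it contains a ball $B_t(p,r)$ of fixed radius, and it is covered by the two tubes just described. This gives the asymptotics of $R_-$. The only points of $V$ whose curvature stays bounded lie in the ends found above. These ends are distinct, since the central sphere through $p$ separates them in $V$. So they are exactly the ends attached to $p$.
\end{proof}

\subsection{Points of Infinite Order}

\begin{lemma}\label{infinite}
Let $p$ have infinite order, and let $0<\eps<1$.
\begin{enumerate}
\item[(a)] If the singularity at $p$ is Type-II, then $R_-$ is not $O(|t|^{-2+\eps})$.
\item[(b)] For any end attached to $p$, $R_+$ is not $O(t^{-2+\eps})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\gamma=\eps/4$. Blow-ups in $B_t(p,|t|^\gamma)$ are noncompact and have constant scalar curvature. So this ball consists of $o(1)$-neck points.

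(a) Suppose $R_-=O(|t|^{-2+\eps})$. By (F3), distances from $p$ which are less than $r/2$ decrease by at most $C|t'|^{\eps/2}$ after time $t'$. Fix $t'$ near $0$. Then there is $r'>0$ such that $B_t(p,r')\subset V=B_{t'}(p,|t'|^\gamma)$ for all $t\in[t',0)$. The central sphere through $p$ at time $t'$ does not bound in $V$. By continuity, neither does the central sphere at any later time.

For small $r''$ and $t$ near $0$, the curvature is large on $B_t(p,3r'')$, by (F1). So this ball is covered by necks and caps. If a cap met $B_t(p,r'')$, the central sphere would bound in $V$. Hence $B_t(p,r'')$ consists of neck points. Their worldlines exist until time $0$, so they have $R\le2/|t|$ by (F1). Thus the singularity is not Type-II.

(b) Suppose $R_+=O(t^{-2+\eps})$. Let $x$ go out the end, and put $\theta=1/R(x,0)$. Since the end is attached to $p$, Lemma \ref{ends} and (F3) give a point $x'$, much farther out, with $d_{-\theta}(x',p)\le C\sqrt\theta$. By Lemma \ref{ends}, $\theta R(x,-\theta)\to\frac12$. So $x\notin B_{-\theta}(p,\theta^\gamma)$. Applying (F3) before and after time $0$, we get
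$$d_t(x,x')\ge\theta^\gamma-C\sqrt\theta-C\theta^{\eps/2}\ge\theta^\gamma/2,\qquad 0\le t\le2\theta.$$

Fix a small $\lambda_0>0$. While $\lambda(x,t)\le\lambda_0$ we have $\partial_tR\ge R^2/2$ at $x$. Since the curvature stays finite, there is a first time $t\le2\theta$ at which $\lambda(x,t)=\lambda_0$. Until then the central sphere through $x$ separates $x'$ from $\Sigma$. The blow-up at $(x,t)$ is noncompact and is not the cylinder, so it is the Bryant soliton. Hence the side of this sphere away from $\Sigma$ has diameter $O(\sqrt\theta)$. This contradicts the distance bound.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{samerate})]
By Lemma \ref{infinite}, $p$ has finite order. Since the singularity is Type-II, Theorem \ref{main} shows that only one end is attached. So $k$ is odd, and both $R_-(-t)$ and $R_+(t)$ are asymptotic to $Q(t)$.
\end{proof}

\section{Uniqueness of the Emerging Flow}\label{sec:uni}

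We use the following theorem of Bamler and Kleiner \cite[Theorem 1.3]{BK}. There is $\eps_{\mathrm{can}}>0$ such that, if two Ricci flow spacetimes are $0$-complete and satisfy the $\eps_{\mathrm{can}}$-canonical neighborhood assumption below some scale, then an isometry of their initial slices extends to an isometry of the spacetimes. Here $0$-complete means that spatial paths and worldlines of finite length and bounded curvature have limits. We will verify these hypotheses for the flow $g'$ of Theorem \ref{unique}.

By the maximum principle, $g'$ satisfies $R\ge-3/(2t)$ and the Hamilton--Ivey estimate at the scale $t$. Let $\nu_{x,t;s}$ be its conjugate heat kernel measures. We need three facts from \cite{Ba1}, which hold for complete flows with bounded curvature on compact time intervals \cite{Ba2}.
\begin{enumerate}
\item[(H1)] Each $\nu_{x,t;s}$ has a \emph{center} $y$, with $\int d_s^2(y,\cdot)\,d\nu_{x,t;s}\le C(t-s)$. Centers for $x$ and $x'$ are at distance at most $d_t(x,x')+C\sqrt{t-s}$.
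\item[(H2)] $\int R\,d\nu_{x,t;s}\le\min\{R(x,t),\ \tfrac3{2(t-s)}\}$.
\item[(H3)] If a center $y$ of $\nu_{x,t;t/4}$ has $\operatorname{Vol}B_{t/4}(y,\sqrt t)\ge c\,t^{3/2}$, then the flow is $\kappa(c)$-noncollapsed at $(x,t)$ below the scale $\sqrt t/2$. This combines Theorem 8.1, Corollary 5.11 and Theorem 6.1 of \cite{Ba1} with the lower bound on $R$.
\end{enumerate}

\begin{proof}[Proof (of Theorem \ref{unique})]
For $y\in U$ put $\theta(y)=1/\max\{R(y,0),1\}$. The sets $\{\theta\ge a\}$, $a>0$, are compact.

\textbf{The horns persist.} Let $t_i\to0$, and let $y_i\in U$ satisfy $\theta(y_i)/t_i\to\vartheta\in(0,\infty]$. Rescale by $1/t_i$. By Lemma \ref{ends}, the initial metrics based at $y_i$ converge to the cylinder with lifetime $\vartheta$, or to $\real^3$ if $\vartheta=\infty$.

The flows then converge, for times in $[0,\vartheta)$, to the shrinking cylinder or to static $\real^3$. Indeed, we may apply pseudolocality \cite{P1,CTY,Ch} from positive times so small that $g'$ is still close to its initial value on larger and larger balls. This gives a complete limit of bounded curvature for a definite time. It is the standard solution by \cite{CZ}, and we repeat the argument.

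\textbf{The heat kernel stays in a neck.} We work in the rescaled flows, so that $t_i$ becomes $1$. Let $x_i\in M'$, and write $\nu_s=\nu_{x_i,1;s}$. Suppose that a center of $\nu_{1/4}$ is at bounded distance from a point $y_i$ as above.

Let $\chi$ be a cutoff function at a large fixed scale $L$ around $y_i$, pulled back from the limit. Fix $s\in[\frac14,1]$ with $s<\vartheta$. For large $i$ we have $|\Box\chi|\le C/L^2$ up to time $s$, with $C$ independent of $s$. Also $\frac d{ds}\int\chi\,d\nu_s=\int\Box\chi\,d\nu_s$. So by (H1) we can choose $L$, independent of $s$, such that for large $i$
\begin{equation}\label{mass}
\int\chi\,d\nu_s\ge\frac12,\qquad\text{and hence}\qquad \int R\,d\nu_s\ge\frac1{3(\vartheta-s)}-6.
\end{equation}
Letting $s\nearrow\vartheta$, we see from (H2) that $\vartheta=\frac12$ is impossible.

\textbf{All centers lie in $U$.} The set $U_i=\{\theta>t_i/2\}$ is open and relatively compact in $U$, and $\theta=t_i/2$ on its boundary. By the previous step, the distance at time $\frac14$ from $\partial U_i$ to the set of all centers of the measures $\nu_{x,1;1/4}$, $x\in M'$, tends to infinity.

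For a fixed $o\in U$, the same cutoff argument shows that the centers of $\nu_{o,1;1/4}$ are at bounded distance from $o$. So they lie in $U_i$. Since $M'$ is connected, (H1) shows that all centers lie in $U_i$ for large $i$. The first step now applies at these centers. By (H3) there is $\kappa>0$ such that, for all small $t$, the flow $g'$ is $\kappa$-noncollapsed at time $t$ below the scale $\sqrt t/2$.

\textbf{Canonical neighborhoods.} Let $(x_i,t_i)$ be any sequence with $t_i\to0$. Let $y_i\in U_i$ be a center of $\nu_{1/4}$, and define $\vartheta$ as above.

If $\vartheta\le1$, then \eqref{mass} and (H2) give $t_iR(x_i,t_i)\to\infty$ in the original flow. We have pinching and noncollapsing on $[t_i/2,t_i]$. So Perelman's canonical neighborhood theorem \cite[Theorem 12.1]{P1} shows that the blow-up at $(x_i,t_i)$ is a $\kappa$-solution. Its proof applies unchanged to complete flows of bounded curvature.

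If $\vartheta>1$, take $s=1$ in \eqref{mass}. Then $x_i$ lies in the support of $\chi$. So $x_i\in U$ and $\theta(x_i)/t_i\to\vartheta$. Either $x_i$ converges in $U$, or $\theta(x_i)\to0$. In the second case the first step, applied at the scale $\theta(x_i)$, shows that $(x_i,t_i)$ is an $o(1)$-neck point with $R\to\infty$.

So every sequence with $t_i\to0$ has a subsequence which either converges to a point of $U\times\{0\}$, or has $R\to\infty$ and blows up to a $\kappa$-solution. At times bounded away from $0$ and $t_*$, the flow is complete with bounded curvature. Hence, for each $t'<t_*$, the spacetime
$$(U\times\{0\})\cup(M'\times(0,t'])$$
is $0$-complete and satisfies the canonical neighborhood assumption below some scale.

The same holds for the component of $\M_{[0,t']}$ containing $U$. Its initial slice is $U$, by \cite[Proposition 5.17]{KL}. The theorem of Bamler and Kleiner gives the isometry. Finally, $R$ is proper on $\M_t$ and bounded on $(M',g'(t))$, so $M'$ is compact.
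\end{proof}

\appendix
\section{Notation}

\begin{tabular}{l l l}
Symbol & Meaning & First use\\
\midrule
$\M$, $\Omega$ & The singular Ricci flow and its slice at time $0$ & Section 1.1\\
$R_-$, $R_+$ & Maximal curvature before and after the singularity & Section 1.1\\
$k$, $c$, $Q$ & Order, leading coefficient, and rate & Theorem \ref{main}\\
$\lambda$ & Least eigenvalue of $\Rc/R$ & Section 2.1\\
$z$, $H$ & A solution of the heat equation and its Hessian & Section 2.2\\
$T$ & $t+\Area/8\pi$ for a level sphere of $z$ & Section 2.3\\
$q$, $t_e$ & Slope of a neck and its exit time & Theorem \ref{transport}\\
$s$, $y$, $\xi$ & Parabolic coordinates & Section \ref{sec:asy}\\
$\sigma$ & Weighted size of $H$ & Section 4.2\\
$W_\gamma$ & The intermediate region $|z|\le|t|^\gamma$ & Section 4.3
\end{tabular}

\end{document}
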